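\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{BasicExample}{Basic Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\ft}{\mathfrak t}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Cohomology of convex projective manifolds]{Tube domains and the cohomology of convex projective manifolds}
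\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subset\SL^\pm(V)$, $\dim V=n+1$, divide a properly convex domain. We prove that $H^j(\Gamma,\Lambda^pV\otimes U)=0$ for $j<\min(p,n+1-p)$ and every finite dimensional unitary representation $U$. The vanishing comes with an explicit spectral gap which depends neither on $\Gamma$ nor on the domain, and the domain need not be symmetric. We deduce local rigidity theorems in $\SO(n+1,n+1)$ and in the split groups $E_7$ and $E_8$. We also construct, in every odd dimension $n\ge3$, closed non-arithmetic hyperbolic manifolds with an integral local system whose torsion homology grows exponentially in every exhaustive tower of normal covers.
\end{abstract}
\keywords{Divisible convex sets, tube domains, affine spheres, vanishing theorems, analytic torsion, non-arithmetic lattices}
\subjclass[2020]{Primary 22E40, 57N16; Secondary 32Q15, 58J52}
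\maketitle

\section*{Introduction}

\noindent
Calabi and Weil proved that a closed hyperbolic manifold of dimension at least three is infinitesimally rigid. Matsushima and Murakami \cite{MM63} and Raghunathan \cite{Ra65} turned their argument into a vanishing theory for the cohomology of a cocompact lattice with coefficients in a finite dimensional representation, see \cite{BW00}. For some representations the Laplacian is even bounded away from zero in all degrees, uniformly in the lattice. Bergeron and Venkatesh \cite{BV13} call these \emph{strongly acyclic}. They used them to show that the torsion in the homology of arithmetic groups can grow exponentially in a tower of covers.

All of this rests on the Casimir operator, hence on a transitive group of symmetries. In this paper we treat two problems that lie outside its reach.

The first concerns a discrete group $\Gamma\subset\SL^\pm(V)$, $\dim V=m=n+1$, acting cocompactly on a properly convex domain $\Omega$ in the projective space of $V$. If $\Omega$ is an ellipsoid then $\Gamma$ is a hyperbolic lattice. But there are many other examples \cite{JM87,Be06,Ka07}, some with $\Gamma$ not isomorphic to any lattice. \emph{Do the classical vanishing theorems hold for them?} Semicontinuity gives an answer for generic deformations of a symmetric example. It says nothing about a given $\Omega$, and it gives no information about the examples which are not such deformations.

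The second concerns torsion. Exponential growth is expected for towers over non-arithmetic hyperbolic manifolds as well, see \cite{BD15,Le18} for dimension three. However, the known proofs \cite{BV13,MP14,ABB17} need a strongly acyclic representation which preserves a lattice, and they obtain it from arithmeticity. \emph{Is there a closed non-arithmetic hyperbolic manifold with exponential growth of torsion in an exhaustive tower?} To our knowledge no example was known, for any integral local system.

We answer the first question for all exterior powers of $V$, and as a consequence we answer the second. Here is the idea, with definitions postponed. Let $C\subset V$ be the cone over $\Omega$. It is a real form of the tube $T=V+iC$, which carries a canonical K\"ahler metric. The conjugation $\tau$ fixing $iC$ is an isometry, so on $T$ we have
\begin{equation}\tag{a}
\tau^*\Delta_T=\Delta_T\tau^*,\qquad \tau^*:\{(p,q)\text{-forms}\}\to\{(q,p)\text{-forms}\}.
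\end{equation}
A translation invariant $(p,q)$-form on $T$ is a $q$-form on $C$ with values in $\Lambda^pV^*$. Thus $\tau$ exchanges the degree of a form with the degree of its coefficients. Removing the radial variable produces a shift, and on $\Omega$ we find a unitary equivalence
\begin{equation}\tag{a$'$}
\Delta_{\Lambda^p}^{q}\oplus\Delta_{\Lambda^p}^{q-1}+\left(\tfrac m2-p\right)^2\ \simeq\
\Delta_{\Lambda^q}^{p}\oplus\Delta_{\Lambda^q}^{p-1}+\left(\tfrac m2-q\right)^2 ,
\end{equation}
where the superscript is the degree of the forms. The trivial inequality
\begin{equation}\tag{b}
\Delta_{\Lambda^q}\ge0
\end{equation}
on the right then becomes, on the left,
\begin{equation}\tag{b$'$}
\Delta^j_{\Lambda^p}\ \ge\ \left(\left|j-\tfrac n2\right|+\tfrac12\right)^2-\left(\tfrac m2-p\right)^2 .
\end{equation}
In particular, for $m$ even, $\Lambda^{m/2}V$ is strongly acyclic on \emph{every} convex projective manifold. Finally, a non-arithmetic hyperbolic manifold may well carry a convex projective structure whose holonomy is integral.

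The use of the tube to study an affine manifold is classical. It appears in the work of Cheng and Yau \cite{CY82}, of Tsuchihashi \cite{Ts83} on cusp singularities, and of Shima \cite{Sh86}, who after Koszul \cite{Ko68} proved vanishing theorems of Kodaira--Nakano type for compact Hessian manifolds. The integral holonomy comes from a construction of Ballas and Long \cite{BL20}, which Ballas \cite{Ba20} applied to the manifolds of Gromov and Piatetski-Shapiro \cite{GPS88} in order to produce thin groups. The passage from a spectral gap to the growth of torsion follows \cite{BV13}.

We now outline the paper. In \S1 we collect what is needed about the affine sphere in a convex cone. In \S2 we pass to the tube and prove (a$'$). The estimate (b$'$), the vanishing theorem and the rigidity theorem are in \S3. In \S4 we express the growth rate of torsion as the integral of a projective invariant, and in \S5 we construct non-arithmetic manifolds for which this integral is not zero (Theorem \ref{th:nonarith}). Our results on torsion concern twisted coefficients; the conjectures for trivial coefficients remain open.

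\section{Convex Cones: The Real Picture}

\noindent
The material in this section is known. We recall it in the form in which it will be used.

\subsection{Notation}\hfill

Let $V$ be a real vector space of dimension $m=n+1\ge3$, with linear coordinates $y^1,\dots,y^m$. Let $C\subset V$ be a nonempty open convex cone whose closure contains no line. The set $\Omega$ of rays in $C$ is a \emph{properly convex domain}. We write $\Aut(C)$ for the group of linear maps of determinant $\pm1$ which preserve $C$. It acts properly on $\Omega$.

A discrete subgroup $\Gamma\subset\Aut(C)$ \emph{divides} $\Omega$ if $\Gamma\backslash\Omega$ is compact. If $\Gamma$ is discrete and torsion free, then $\Gamma\backslash\Omega$ is a \emph{convex projective manifold}. All representations are finite dimensional.

\subsection{The affine sphere}\hfill

\begin{theorem}[Cheng--Yau \cite{CY77}]\label{th:CY}
There is a unique smooth function $\varphi:C\to\R$, with positive definite Hessian $g=(\varphi_{jk})$ and tending to $+\infty$ at $\partial C$, such that
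\[
\varphi(ay)=\varphi(y)-\log a\quad(a>0),\qquad \det g=e^{2m\varphi}.
\]
\end{theorem}

This is usually stated on a bounded affine section of $C$, where $u=-e^{-\varphi}$ solves $\det(u_{jk})=(-u)^{-n-2}$ with boundary value zero. By uniqueness, $\varphi$ and $g$ are invariant under $\Aut(C)$.

The level set $S=\{\varphi=0\}$ is the \emph{affine sphere}. It meets each ray once, and we identify it with $\Omega$. The restriction $g_S$ of $g$ to $S$ is the \emph{Blaschke metric}. At each point of $C$ the form $g$ is an inner product on $V$, so it also defines metrics on the flat bundles with fibers $\Lambda^pV$ and $\Lambda^pV^*$.

\begin{lemma}\label{le:polar}
Write the points of $C$ as $y=e^ts$ with $t\in\R$ and $s\in S$. Then the following hold:
\begin{enumerate}
\item $g=dt^2+g_S$.
\item The inner product on $\Lambda^pV^*$ at $e^ts$ is $e^{2pt}$ times the one at $s$.
\item $(\det g)\,dy=e^{-mt}\,dt\,d\vol_S$.
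\item The inner product on $\Lambda^mV$ is constant along $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $t=-\varphi$. Homogeneity gives $\sum_j y^j\varphi_j=-1$, and hence $\sum_jy^j\varphi_{jk}=-\varphi_k$. So the Euler field $\partial_t$ is the gradient of $t$, and it has length one. Since $\varphi_{jk}(ay)=a^{-2}\varphi_{jk}(y)$, the dilations are isometries. This proves (1) and (2). Statements (3) and (4) follow from $(\det g)^{1/2}=e^{-mt}$.
\end{proof}

\begin{BasicExample} The light cone.

Let $f$ be a quadratic form of signature $(n,1)$ and let $C$ be a component of $\{f<0\}$. Then $\Omega$ is an ellipsoid and $\varphi=-\frac12\log(-f)$ up to an additive constant. Thus $S$ is a sheet of a hyperboloid and $g_S$ has curvature $-1$. The metrics on the bundles $\Lambda^pV$ are those of \cite{MM63}.
\end{BasicExample}

\subsection{Dependence on the domain}\hfill

We give the set of properly convex domains the Hausdorff topology. The first statement below is due to Benz\'ecri \cite{Bz60}, the other two to Benoist and Hulin \cite[\S3]{BH13}.

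\begin{proposition}\label{pr:BH}
The following hold:
\begin{enumerate}
\item $\SL^\pm(V)$ acts cocompactly on the space of pairs $(\Omega,x)$ with $x\in\Omega$.
\item If $\Omega_i\to\Omega$, then the corresponding functions $\varphi$ converge, with all derivatives, uniformly on compact subsets of $C$.
\item The Blaschke metric and the Hilbert metric of $\Omega$ are bi-Lipschitz equivalent, with a constant depending only on $n$. In particular $g_S$ is complete.
\end{enumerate}
\end{proposition}

\section{Convex Cones: The Complex Picture}

\subsection{The tube}\hfill

Let $T=V+iC$, with coordinates $z=x+iy$, and give it the metric
\[
\sum_{j,k}\varphi_{jk}(y)\,(dx^jdx^k+dy^jdy^k).
\]
This metric is K\"ahler, a multiple of $\varphi(y)$ being a potential. Hence its Hodge Laplacian satisfies
\begin{equation}\label{eq:kahler}
\Delta_T=2(\bar\partial\bar\partial^*+\bar\partial^*\bar\partial).
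\end{equation}
The translations by $V$, the dilations $z\mapsto az$ and the group $\Aut(C)$ act by holomorphic isometries. The map
\[
\tau(z)=-\bar z
\]
is an anti-holomorphic isometry with fixed point set $iC$. It normalizes the translations, and it commutes with the dilations and with $\Aut(C)$.

\subsection{Homogeneous forms}\hfill

Fix a Hermitian vector space $U$. For $0\le p,q\le m$ let $\cB^{p,q}$ be the space of smooth $U$-valued $(p,q)$-forms $\omega$ on $T$ which are invariant under $V$ and whose pull-back under $z\mapsto az$ is $a^{m/2}\omega$, for all $a>0$. Then $\Delta_T$ preserves $\cB^{p,q}$, and $\tau^*\cB^{p,q}=\cB^{q,p}$.

Let $\cA^j(p)$ be the space of smooth $j$-forms on $S$ with values in $\Lambda^pV^*\otimes U$. It is zero for $j=-1$ and $j=m$. Denote by $d_S$ the exterior derivative for the flat connection, by $\delta_S$ its formal adjoint for the metrics of \S1.2, and put $\Delta=d_S\delta_S+\delta_Sd_S$. Set
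\[
\kappa_p=\frac m2-p .
\]

To $\beta=(\beta_0,\beta_1)\in\cA^q(p)\oplus\cA^{q-1}(p)$ we attach the $q$-form on $C=\R\times S$
\[
\alpha=e^{\kappa_pt}(\beta_0+dt\wedge\beta_1)=\sum_{|I|=p,\,|J|=q}\alpha_{IJ}(y)\,dy^I\otimes dy^J .
\]
Here $dy^I\in\Lambda^pV^*$ is the coefficient and $dy^J$ is the form. We then define
\[
\Phi_{p,q}\beta=\sum\alpha_{IJ}(y)\,dz^I\wedge d\bar z^J .
\]

\begin{lemma}\label{le:Phi}
The map $\Phi_{p,q}:\cA^q(p)\oplus\cA^{q-1}(p)\to\cB^{p,q}$ is an $\Aut(C)$-equivariant bijection, and $|\Phi_{p,q}\beta|^2(is)=2^{p+q}|\beta|^2(s)$ for $s\in S$.
\end{lemma}

\begin{proof}
The substitution $dy^I\otimes dy^J\mapsto dz^I\wedge d\bar z^J$ identifies the $q$-forms on $C$ with values in $\Lambda^pV^*\otimes U$ with the $V$-invariant $(p,q)$-forms on $T$. It is equivariant, and it multiplies squared norms by $2^{p+q}$. Under $z\mapsto az$ the form $dz^I$ is multiplied by $a^p$. So $\cB^{p,q}$ corresponds to the forms $\alpha$ which are homogeneous of degree $\kappa_p$, that is, those for which $e^{-\kappa_pt}\alpha$ is independent of $t$.
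\end{proof}

\begin{proposition}\label{pr:radial}
$\Delta_T\,\Phi_{p,q}=\Phi_{p,q}\,(\Delta+\kappa_p^2)$.
\end{proposition}

\begin{proof}
We use the identification in the preceding proof for all $V$-invariant forms. Let $d$ be the flat exterior derivative on $C$, and let $d^*$ be its formal adjoint for the pointwise norms defined by $g$ and the measure $(\det g)\,dy$.

For a function of $y$ we have $\partial/\partial\bar z^j=\frac i2\,\partial/\partial y^j$. Hence $\bar\partial$ corresponds to $(-1)^p\frac i2\,d$. The operator $\bar\partial^*$ preserves invariant forms, so it can be computed on the quotient of $T$ by a lattice in $V$, using invariant test forms. The volume element of $T$ is $(\det g)\,dx\,dy$. Taking the factor $2^{p+q}$ into account, we find that $\bar\partial^*$ corresponds to $-(-1)^p\,i\,d^*$. By \eqref{eq:kahler}, $\Delta_T$ therefore corresponds to $dd^*+d^*d$.

Write an arbitrary form on $C$ as $\alpha=e^{\kappa_pt}\beta$, with $\beta=\beta_0(t)+dt\wedge\beta_1(t)$. By Lemma \ref{le:polar}, and since $2\kappa_p+2p-m=0$,
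\[
\int_C|\alpha|^2(\det g)\,dy=\int_\R\int_S\left(|\beta_0(t)|^2+|\beta_1(t)|^2\right)d\vol_S\,dt .
\]
So, acting on $\beta$,
\[
d=d_S+dt\wedge(\partial_t+\kappa_p),\qquad d^*=\delta_S+\iota_{\partial_t}(-\partial_t+\kappa_p).
\]
The operators $d_S$ and $\delta_S$ commute with $\partial_t$, and they anticommute with $dt\wedge$ and $\iota_{\partial_t}$. Hence
\[
dd^*+d^*d=\Delta-\partial_t^2+\kappa_p^2 .
\]
Now take $\beta$ independent of $t$.
\end{proof}

We arrive at (a$'$).

\begin{theorem}\label{th:symmetry}
The map $\sigma=\Phi_{q,p}^{-1}\circ\tau^*\circ\Phi_{p,q}$ is a linear isomorphism
\[
\sigma:\cA^q(p)\oplus\cA^{q-1}(p)\to\cA^p(q)\oplus\cA^{p-1}(q)
\]
which preserves pointwise norms, commutes with $\Aut(C)$ and with the unitary group of $U$, and satisfies
\[
\sigma\,(\Delta+\kappa_p^2)=(\Delta+\kappa_q^2)\,\sigma .
\]
\end{theorem}

\begin{proof}
As $\tau$ is an isometry, $\tau^*$ commutes with $\Delta_T$. As it fixes $iS$ pointwise, $\tau^*$ preserves norms at the points of $iS$. Apply Lemma \ref{le:Phi} and Proposition \ref{pr:radial}.
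\end{proof}

\section{Vanishing and Rigidity}

\subsection{The spectral gap}\hfill

\begin{theorem}\label{th:gap}
Let $M=\Gamma\backslash\Omega$ be a convex projective manifold, not necessarily compact, and let $U$ be a unitary representation of $\Gamma$. Let $0\le p\le m$ and $0\le j\le n$. Every compactly supported smooth $j$-form $\omega$ on $M$ with values in the flat bundle $\Lambda^pV\otimes U$ satisfies
\[
\langle\Delta\omega,\omega\rangle\ \ge\ \left[\left(\left|j-\frac n2\right|+\frac12\right)^2-\left(\frac m2-p\right)^2\right]\|\omega\|^2 .
\]
In particular, if $m=2k$, then $\Delta\ge1$ in all degrees for $\Lambda^kV\otimes U$.
\end{theorem}

\begin{proof}
We have $\Lambda^pV\simeq\Lambda^{m-p}V^*\otimes\Lambda^mV$ isometrically, and $\Lambda^mV$ is a flat unitary line bundle by Lemma \ref{le:polar}(4). Since $\kappa_{m-p}^2=\kappa_p^2$, it is enough to treat $\Lambda^pV^*\otimes U$.

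By equivariance $\sigma$ descends to $M$, where it preserves supports and $L^2$ inner products. Take $\beta=(\omega,0)$ and $q=j$, or else $\beta=(0,\omega)$ and $q=j+1$. In both cases
\[
\langle(\Delta+\kappa_p^2)\omega,\omega\rangle=\langle(\Delta+\kappa_q^2)\sigma\beta,\sigma\beta\rangle\ge\kappa_q^2\|\omega\|^2 .
\]
Finally, $\max(|\kappa_j|,|\kappa_{j+1}|)=|j-\frac n2|+\frac12$, and this is at least $1$ when $n$ is odd.
\end{proof}

\begin{theorem}\label{th:vanishing}
Let $\Gamma$ divide $\Omega$, let $U$ be a unitary representation of $\Gamma$, and put $p'=\min(p,m-p)$. Then
\[
H^j(\Gamma,\Lambda^pV\otimes U)=0\qquad\text{unless}\qquad p'\le j\le n-p' .
\]
\end{theorem}

\begin{proof}
By Selberg's lemma $\Gamma$ has a torsion free subgroup of finite index, and restriction to it is injective on cohomology. So we may assume that $M=\Gamma\backslash\Omega$ is a closed manifold. It is aspherical, hence by the Hodge theorem the cohomology of $\Gamma$ is the kernel of $\Delta$. The constant in Theorem \ref{th:gap} is positive if $j<p'$ or $j>n-p'$.
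\end{proof}

\begin{BasicExample} The light cone, continued.

Here $\Lambda^2V\simeq\mathfrak{so}(n,1)$. For $p=2$, $j=1$ and $n\ge3$, Theorem \ref{th:vanishing} is the theorem of Calabi and Weil. For $n=3$ the lower bounds in degrees $0,1,2,3$ are $4,1,1,4$. For $p=1$ the theorem makes no claim about $H^1(\Gamma,V)$, and indeed totally geodesic hypersurfaces give nonzero classes in that group \cite{JM87}.
\end{BasicExample}

\subsection{Local rigidity}\hfill

The next statement is of the same kind as the theorem of Goldman and Millson \cite{GM87} on complex hyperbolic lattices: the group may deform inside $H$, but it cannot leave $H$.

\begin{theorem}\label{th:rigid}
Let $\Gamma\subset\SL(V)$ divide $\Omega$, and let $H\subset G$ be one of the following:
\begin{enumerate}
\item $\GL(V)\subset\SO(V\oplus V^*)\simeq\SO(m,m)$, with $m\ge4$;
\item the image of $\SL(8,\R)$ in the split adjoint group $E_{7(7)}$, with $m=8$;
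\item the image of $\SL(9,\R)$ in the split group $E_{8(8)}$, with $m=9$.
\end{enumerate}
Then every homomorphism $\Gamma\to G$ sufficiently close to the natural one is conjugate to a homomorphism with values in $H$.
\end{theorem}

\begin{proof}
As a module for $\SL(V)$, the quotient $\mathfrak g/\mathfrak h$ is $\Lambda^2V\oplus\Lambda^{m-2}V$, $\Lambda^4V$ and $\Lambda^3V\oplus\Lambda^6V$ in the three cases. So $H^1(\Gamma,\mathfrak g/\mathfrak h)=0$ by Theorem \ref{th:vanishing}. A theorem of Stowe \cite{St80} says that if a finitely generated group acts smoothly on a manifold with a fixed point, and its first cohomology with values in the tangent space at that point vanishes, then every $C^1$-close action has a fixed point nearby. We apply this to $eH\in G/H$.
\end{proof}

\section{Torsion in Towers of Covers}

\noindent
From now on $n$ is odd and $m=2k$. An \emph{exhaustive tower} in $\Gamma$ is a decreasing sequence of normal subgroups $\Gamma_i$ of finite index with trivial intersection. We follow \cite[\S4]{BV13}, except that the heat kernel is no longer homogeneous and we must keep track of its dependence on the point.

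\subsection{The torsion density}\hfill

Let $N$ be a complete Riemannian $n$-manifold, and let $E$ be a flat complex vector bundle on $N$ with a Hermitian metric, not necessarily parallel. The Laplacians $\Delta^j$ on $E$-valued forms are essentially self-adjoint, and $\cos(r\sqrt{\Delta^j})$ propagates with speed at most one \cite{Ch73}. Call $(N,E)$ \emph{admissible} if $\Delta^j\ge1$ for all $j$. Put
\[
\theta(u,x)=\sum_j(-1)^jj\,\mathrm{tr}\,e^{-u\Delta^j}(x,x).
\]
As $n$ is odd, for $u\to0$ we have
\[
\theta(u,x)=\sum_{l=0}^{(n-1)/2}a_l(x)u^{l-n/2}+\theta_0(u,x),\qquad\theta_0(u,x)=O(u^{1/2}).
\]
For an admissible pair we define the \emph{torsion density} $\ft$ by
\begin{equation}\label{eq:density}
2\,\ft(x)=\sum_l\frac{a_l(x)}{l-n/2}+\int_0^1\theta_0(u,x)\frac{du}u+\int_1^\infty\theta(u,x)\frac{du}u .
\end{equation}
If $N$ is closed, then $\int_N\ft$ is the logarithm of the Ray--Singer torsion.

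\begin{lemma}\label{le:local}
Suppose that admissible pointed pairs $(N_i,E_i,x_i)$ converge to an admissible $(N,E,x)$, smoothly on compact sets. Then $\ft_i(x_i)\to\ft(x)$.
\end{lemma}

\begin{proof}
This is the finite propagation argument of \cite{CGT82}. Let $\chi$ be an even smooth function, equal to one on $[-1,1]$ and supported in $[-2,2]$. For $R\ge1$ insert $\chi(r/R)+(1-\chi(r/R))$ into
\[
e^{-u\lambda^2}=(4\pi u)^{-1/2}\int_\R e^{-r^2/4u}\cos(r\lambda)\,dr ,
\]
and call the two parts $f(\lambda)$ and $h(\lambda)$. Integration by parts gives $(1+\lambda^2)^l|h(\lambda)|\le C_l\,e^{-R^2/8u}$ for every $l$. By the spectral theorem and interior elliptic estimates on the unit ball about $x_i$, the kernel of $h(\sqrt{\Delta^j})$ at $(x_i,x_i)$ is $O(e^{-R^2/8u})$, uniformly in $i$, $R$ and $u$. The kernel of $f(\sqrt{\Delta^j})$ at $(x_i,x_i)$ depends only on the ball of radius $3R$ about $x_i$.

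For fixed $R$ and large $i$, we transplant these balls, with their bundles and operators, into one closed manifold. We do this in such a way that the operators extend to non-negative operators of Laplace type which converge in $C^\infty$. The same decomposition applies there, so the transplantation changes $\theta_i(u,x_i)$ by $O(e^{-R^2/8u})$. On a closed manifold the heat kernel and the coefficients of its short time expansion depend continuously on the operator, and the remainder estimate is locally uniform.

Taking $R=1$, we see that the coefficients $a_l$ converge and that $\theta_0=O(u^{1/2})$ uniformly in $i$. Letting $R\to\infty$, we see that $\theta_i(u,x_i)\to\theta(u,x)$ for every $u>0$, and the same holds for each degree separately. For $u\ge1$, admissibility gives
\[
0\le\mathrm{tr}\,e^{-u\Delta^j}(x_i,x_i)\le e^{1-u}\,\mathrm{tr}\,e^{-\Delta^j}(x_i,x_i).
\]
Now use dominated convergence in \eqref{eq:density}.
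\end{proof}

By Theorem \ref{th:gap}, for every properly convex $\Omega$ the pair $(\Omega,\Lambda^kV\otimes\C)$ is admissible. Denote its torsion density by $\ft(\Omega,x)$.

\begin{corollary}\label{co:bounded}
The function $\ft(\Omega,x)$ is invariant under $\SL^\pm(V)$, continuous in $(\Omega,x)$, and bounded by a constant depending only on $n$.
\end{corollary}

\begin{proof}
Invariance is clear. Continuity follows from Lemma \ref{le:local} and Proposition \ref{pr:BH}(2), (3). Boundedness then follows from Proposition \ref{pr:BH}(1).
\end{proof}

\begin{BasicExample} The light cone, continued.

For an ellipsoid, $\ft(\Omega,x)$ is a constant $\ft_0$, the $L^2$-torsion per unit volume of hyperbolic $n$-space with coefficients in $\Lambda^kV$. By \cite[Prop.~5.2]{BV13} this invariant is nonzero, of sign $(-1)^{(n-1)/2}$, for every irreducible representation of $\SO_0(n,1)$. It is additive in the representation, so
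\begin{equation}\label{eq:sign}
(-1)^{(n-1)/2}\,\ft_0>0 .
\end{equation}
\end{BasicExample}

\subsection{The limit formula}\hfill

We need M\"uller's form of the Cheeger--M\"uller theorem \cite{Mu93}, see also \cite[\S2]{BV13}. Let $N$ be closed, oriented and of odd dimension, and let $\cL$ be a local system of free abelian groups of finite rank such that $\cL\otimes\C$ is acyclic. Then, for any choice of metrics, the logarithm of the Ray--Singer torsion of $\cL\otimes\C$ equals $\sum_j(-1)^j\log|H_j(N,\cL)|$.

\begin{theorem}\label{th:limit}
Let $M=\Gamma\backslash\Omega$ be a closed convex projective manifold of odd dimension, with $\Gamma\subset\SL(V)$. Let $\cL$ be a $\Gamma$-module, free of finite rank over $\Z$, such that
\begin{equation}\label{eq:integral}
\cL\otimes\C\simeq\Lambda^kV\otimes U\qquad\text{with $U$ unitary.}
\end{equation}
Then for every exhaustive tower the groups $H_j(\Gamma_i,\cL)$ are finite, and
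\[
\lim_{i\to\infty}\frac1{[\Gamma:\Gamma_i]}\sum_j(-1)^j\log|H_j(\Gamma_i,\cL)|=\dim U\int_M\ft(\Omega,x)\,d\vol_S(x).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{th:gap} the pairs $(\Gamma_i\backslash\Omega,\cL\otimes\C)$ are admissible. So they are acyclic, and the homology groups are finite. The alternating sum is then the integral over $\Gamma_i\backslash\Omega$ of the torsion density $\ft_i$.

Lift $\ft_i$ to a function on $\Omega$. It is $\Gamma$-invariant, since $\Gamma_i$ is normal. The injectivity radius of $\Gamma_i\backslash\Omega$ tends to infinity, and on $\Omega$ the bundle is an orthogonal sum of $\dim U$ copies of $\Lambda^kV\otimes\C$. Hence Lemma \ref{le:local} gives $\ft_i(x_i)\to\dim U\cdot\ft(\Omega,x)$ whenever $x_i\to x$ in $\Omega$. As $M$ is compact, the convergence is uniform, and the formula follows.
\end{proof}

Condition \eqref{eq:integral} holds, for example, if $\Gamma\subset\SL(m,\Z)$ and $\cL=\Lambda^k\Z^m$.

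\section{Non-arithmetic Hyperbolic Manifolds}

\noindent
We want manifolds for which \eqref{eq:integral} holds and for which $\Omega$, seen from most points, is close to an ellipsoid. We take hybrids in the sense of \cite{GPS88} in which one constituent is much larger than the other, and we glue the pieces by an integral matrix as in \cite{BL20,Ba20}.

\subsection{The hybrids}\hfill

Let $n\ge3$ be odd and $V=\R^m$. Put
\[
b=2^{1/4},\qquad K=\Q(\sqrt2),\qquad L=\Q(b),
\]
and let a bar denote the automorphism $b\mapsto-b$ of $L$ over $K$. Let
\[
c=2+b,\qquad\nu=c\bar c=4-\sqrt2 .
\]
The norm of $\nu$ over $\Q$ is $14$. So $\nu$ is not a square in $K$, and $c$ divides $14$ in $\cO_L$. Consider the forms
\[
f_0=-\sqrt2\,x_1^2+x_2^2+\dots+x_n^2,\qquad f_1=f_0+x_m^2,\qquad f_2=f_0+\nu x_m^2 .
\]
Their Galois conjugates are positive definite. Since $m$ is even and the ratio of their discriminants is $\nu$, the forms $f_1$ and $f_2$ are not similar over $K$.

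For $l=0,1,2$ let $\B_l$ be the ellipsoid of rays with $f_l<0$ and $x_1>0$. Let $\Pi_l$ be the group of those elements of $\SO(f_l,\cO_K)$ which preserve $\B_l$ and are congruent to the identity modulo $14$. It is a torsion free cocompact arithmetic lattice. Put
\[
\Sigma=\Pi_0\backslash\B_0,\qquad X_1=\Pi_1\backslash\B_1,\qquad X_2=\Pi_2\backslash\B_2 .
\]
For $l=1,2$ we have $\B_0=\B_l\cap\{x_m=0\}$. An element of $\Pi_l$ preserving $\B_0$ sends the last basis vector $e_m$ to $\pm e_m$, and by the congruence condition the sign is $+$. So the stabilizer of $\B_0$ is $\Pi_0$, and it preserves both sides. The reflection in $\{x_m=0\}$ normalizes $\Pi_l$, so the image of $\B_0$ in $X_l$ is a component of the fixed point set of an isometry. Hence $\Sigma$ is an embedded two-sided totally geodesic hypersurface in both $X_1$ and $X_2$.

Let $\Pi_1^{(r)}$ be the subgroup generated by $\Pi_0$ and by the elements of $\Pi_1$ congruent to the identity modulo $r!$. These subgroups decrease, have finite index, and their intersection fixes $e_m$. Since no lattice fixes $e_m$, their indices tend to infinity. The hypersurface $\Sigma$ lifts, together with a collar, to $X_1^{(r)}=\Pi_1^{(r)}\backslash\B_1$.

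Cut $X_1^{(r)}$ along this lift and cut $X_2$ along $\Sigma$. Glue the positive side in each of them to the negative side in the other. The result is a closed hyperbolic manifold with at most two components. Let $M_r$ be a component of largest volume. We call the copies of $\Sigma$ in $M_r$ the \emph{seams}; there are at most two. Writing $\vol_h$ for hyperbolic volume, we have $\vol_h(M_r)\to\infty$.

\begin{lemma}\label{le:GPS}
$M_r$ is not arithmetic.
\end{lemma}

\begin{proof}
We use three facts from \cite[\S\S1.6, 1.7, 2.6]{GPS88}. A compact hyperbolic $n$-manifold with totally geodesic boundary has Zariski dense fundamental group. Two arithmetic lattices with Zariski dense intersection are commensurable. And if $X_1$ and $X_2$ are commensurable, then $f_1$ and $f_2$ are similar over $K$.

Now $M_r$ contains a piece of $X_1^{(r)}$ and a piece of $X_2$. If it were arithmetic it would be commensurable with both $X_1$ and $X_2$, which is impossible.
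\end{proof}

\subsection{An integral projective structure}\hfill

For $a>0$ let $D_a=\mathrm{diag}(1,\dots,1,a)$. It fixes $\B_0$ pointwise and commutes with $\Pi_0$. Model the pieces of $X_1^{(r)}$ on $\B_1$, and model the pieces of $X_2$ on $D_a\B_2$. Along a seam, a one-sided neighborhood of $\B_0$ in $\B_1$ and one on the opposite side in $D_a\B_2$ fit together, compatibly with $\Pi_0$. This defines a projective structure on $M_r$, whose holonomy lies in the group generated by $\Pi_1$ and $D_a\Pi_2D_a^{-1}$.

For $a=\sqrt\nu$ we have $D_a\B_2=\B_1$, and the structure is the hyperbolic one. The other values of $a$ give its bendings along the seams, in the sense of Johnson and Millson \cite{JM87}. A bending of a closed hyperbolic manifold along disjoint totally geodesic hypersurfaces is properly convex, that is, its developing map is a homeomorphism onto a properly convex domain. This follows from \cite{Ko68,Be05}; see also \cite{Ma12}.

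We take $a=c$, and we write $M_r=\Gamma^{(r)}\backslash\Omega_r$ for the resulting convex projective manifold. Note that $\Gamma^{(r)}\subset\SL(V)$.

\begin{lemma}\label{le:lattice}
The group $\Gamma=\Gamma^{(r)}$ has a module $\cL$ satisfying \eqref{eq:integral}, with $\dim U=8\binom mk$.
\end{lemma}

\begin{proof}
Let $h_l$ be the Hermitian form on $L^m$, relative to $L/K$, with the same matrix as $f_l$. Then $\Pi_l$ preserves $h_l$, and $h_1\circ D_c=h_2$ because $c\bar c=\nu$. The off-diagonal entries of an element of $\Pi_2$ are divisible by $14$, hence by $c$. So $D_c\Pi_2D_c^{-1}$ has entries in $\cO_L$, and
\[
\Gamma\subset\SU(h_1,\cO_L).
\]

Each embedding of $L$ in $\C$ gives a representation of $\Gamma$. For $b\mapsto b$ it is $V\otimes\C$. For $b\mapsto-b$ it is the dual of this, since $h_1$ is invariant. In both cases the $k$-th exterior power is isomorphic to $\Lambda^kV\otimes\C$, because $m=2k$ and $\Gamma\subset\SL(V)$. For $b\mapsto\pm ib$ the bar becomes complex conjugation and $\sqrt2$ goes to $-\sqrt2$. Then $h_1$ becomes positive definite, and the representation is unitary.

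Let $F=\Q(b,i)$, a field of degree $8$, and let $\eta:L\to F$ send $b$ to $ib$. Define
\[
\cL=\Lambda^k\cO_F^m\otimes_{\cO_F}\Lambda^k\cO_F^m ,
\]
with $\gamma\in\Gamma$ acting by $\Lambda^k\gamma\otimes\Lambda^k\eta(\gamma)$. Then $\cL\otimes_\Z\C$ is the sum, over the eight embeddings $\iota:F\to\C$, of the representations $\Lambda^k\iota(\gamma)\otimes\Lambda^k\iota\eta(\gamma)$. Since $\iota\eta(b)=\pm i\,\iota(b)$, exactly one of $\iota|_L$ and $\iota\eta$ is real. So each summand is the tensor product of $\Lambda^kV$ with a unitary representation of dimension $\binom mk$.
\end{proof}

\subsection{The growth rate}\hfill

Away from the seams write $d\vol_S=w_r\,d\vol_h$, where $d\vol_S$ is the Blaschke volume of $\Omega_r$. For $R>0$ let $Z_{r,R}\subset M_r$ be the union of the pieces of $X_2$ and the hyperbolic $R$-neighborhood of the seams. Then
\begin{equation}\label{eq:small}
\vol_h(Z_{r,R})\le\vol_h(X_2)+4\,\vol_h(\Sigma)\int_0^R\cosh^{n-1}(s)\,ds ,
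\end{equation}
and the right side does not depend on $r$.

\begin{lemma}\label{le:compare}
The following hold:
\begin{enumerate}
\item The functions $w_r$ are bounded independently of $r$.
\item For every $\epsilon>0$ there is $R$ such that $|\ft(\Omega_r,x)\,w_r(x)-\ft_0|<\epsilon$ for all $r$ and all $x\in M_r\setminus Z_{r,R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The seams have collars of a width independent of $r$. Across a seam the projective charts differ from the hyperbolic ones by $D_{c/\sqrt\nu}^{\pm1}$, which commutes with the cocompact group $\Pi_0$. Hence there is $\delta>0$, independent of $r$, with the following property: for a point $x$ in a lift of a piece, $\Omega_r$ contains the hyperbolic ball of radius $\delta$ about $x$ in the ellipsoid on which that lift is modeled. The Hilbert metric decreases when the domain grows. So at $x$ the Hilbert metric of $\Omega_r$ is at most a fixed multiple of the hyperbolic metric. Now apply Proposition \ref{pr:BH}(3).

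(2) The point $x$ lies in a piece $N$ of $X_1^{(r)}$. Lift $x$, and let $\widetilde N\subset\Omega_r$ be the lift of $N$ containing it. Choose projective coordinates in which the ellipsoid on which $\widetilde N$ is modeled is the Euclidean unit ball $\B$, and $x=0$. Then $\widetilde N$ is obtained from $\B$ by removing disjoint half-spaces at hyperbolic distance at least $R$ from $0$. In particular $\Omega_r$ contains the Euclidean ball of radius $\tanh R$.

Since $N$ is compact, every ideal point of $\widetilde N$ is an accumulation point of the orbit of $x$ under the stabilizer of $\widetilde N$. As $\Gamma^{(r)}$ acts properly on $\Omega_r$, no such point lies in $\Omega_r$. These points form the complement in $\partial\B$ of a family of disjoint open caps of angular radius at most $\arccos(\tanh R)$.

Fix $\rho>0$. If $\Omega_r$ contained a point of norm $1+\rho$, then by convexity it would contain a cap of $\partial\B$ whose radius is bounded below in terms of $\rho$, for all $R\ge1$. For large $R$ this is impossible. Hence $\Omega_r\to\B$ as $R\to\infty$, uniformly in $r$ and $x$. The claim follows from Proposition \ref{pr:BH}(2) and Corollary \ref{co:bounded}.
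\end{proof}

\begin{theorem}\label{th:nonarith}
Let $n\ge3$ be odd. There are closed non-arithmetic hyperbolic $n$-manifolds $M$ of arbitrarily large volume with the following property. The group $\Gamma=\pi_1(M)$ has a module $\cL$, free of finite rank over $\Z$, and there is a constant $A>0$, such that for every exhaustive tower the groups $H_j(\Gamma_i,\cL)$ are finite and
\[
\lim_{i\to\infty}\frac1{[\Gamma:\Gamma_i]}\sum_j(-1)^{j+(n-1)/2}\log|H_j(\Gamma_i,\cL)|=A .
\]
In particular, for $n=3$,
\[
\liminf_{i\to\infty}\frac{\log|H_1(\Gamma_i,\cL)|}{[\Gamma:\Gamma_i]}\ge A>0 .
\]
\end{theorem}

\begin{proof}
Take $M=M_r$, which is not arithmetic by Lemma \ref{le:GPS}, and take $\cL$ from Lemma \ref{le:lattice}. By Theorem \ref{th:limit} the limit exists for every exhaustive tower, and it equals
\[
A_r=(-1)^{(n-1)/2}\;8\binom mk\int_{M_r}\ft(\Omega_r,x)\,w_r(x)\,d\vol_h(x).
\]
By Corollary \ref{co:bounded} and Lemma \ref{le:compare}(1) the integrand is bounded independently of $r$. By Lemma \ref{le:compare}(2) it is within $\epsilon$ of $\ft_0$ outside $Z_{r,R}$. Since $\vol_h(M_r)\to\infty$, it follows from \eqref{eq:small} and \eqref{eq:sign} that
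\[
\lim_{r\to\infty}\frac{A_r}{\vol_h(M_r)}=8\binom mk\,|\ft_0|>0 .
\]
So $A_r>0$ for all large $r$.

For $n=3$ the group $H_3(\Gamma_i,\cL)$ is finite and torsion free, hence zero. The terms with $j=0$ and $j=2$ enter with a minus sign. This gives the last statement.
\end{proof}

\begin{remark}
Theorems \ref{th:gap} and \ref{th:limit} hold for every domain, strictly convex or not. We have proved that the integral in Theorem \ref{th:limit} is nonzero only when $\Omega$ is close to an ellipsoid from most points of $M$. We do not know its sign in general.
\end{remark}

\end{document}
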